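\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\ovl}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title[Nash-Artin approximation for Bishop surfaces]{The Nash-Artin approximation Property for real algebraic Bishop surfaces}
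\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real algebraic Bishop surfaces in $\C^2$ have the Nash-Artin approximation Property. They are those whose Moser-Webster involutions generate a finite group, that is, those biholomorphic to one of countably many hyperbolic quadrics. In particular the property fails for every elliptic and every parabolic Bishop surface. The main step is the construction of an underdetermined difference equation that has convergent solutions but no algebraic one.
\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Artin \cite{Ar}, convergent solutions of polynomial equations can be approximated to any order by algebraic power series. It is natural to ask for the same conclusion when the equations involve a holomorphic map and its conjugate, and are imposed along a real algebraic manifold $M\subset\C^N$. This is the Nash-Artin approximation Property of N. Mir \cite{Mi}. It is motivated by the comparison of biholomorphic and algebraic equivalence (see \cite{BER}, \cite{BMR}). It holds for minimal CR-manifolds \cite{MMZ} and, more generally, for CR-manifolds of constant orbit dimension \cite{Mi}.

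The first counterexamples are due to G. Rond \cite{Ro}. They are seven Bishop surfaces with Bishop invariant $\gamma=0$, attached to models of walks in the quarter plane whose group is infinite. His later preprint \cite{Ro2} considers the equivalence problem for some Bishop surfaces; he has since reported a mistake in it, and we do not use it.

Our purpose is to settle the question for all real algebraic Bishop surfaces. We prove in Theorem \ref{main} that such a surface has the Nash-Artin approximation Property if and only if it is biholomorphic to the Bishop quadric with invariant $\gamma=1/(2\cos\pi r)$, for a rational number $r\in(0,1/2]$. So the property fails for every surface with any other Bishop invariant, and for every surface that is not equivalent to a quadric. We do not consider degenerate complex tangents, which have no Bishop invariant.

In the elliptic case we find transcendental solutions on an invariant curve. For $\gamma\geq1/2$, small divisors and resonances may prevent the usual functional equations from having convergent solutions. We use instead one nonlinear difference equation in two unknowns. Section \ref{alg} shows by Galois theory that it has no algebraic solution. Section \ref{conv} solves it on a pseudoconvex domain suited to the dynamics, and Section \ref{constr} constructs this domain. The proof is completed in Section \ref{proof}.

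\section{The Nash-Artin approximation Property}

\begin{defi}\cite{Mi}
A germ of a real algebraic manifold $(M,0)\subset(\C^N,0)$ has the Nash-Artin approximation Property if the following holds for all $N'$ and all real algebraic sets $\Gamma\subset\C^N\times\C^{N'}$. Every holomorphic germ $h:(\C^N,0)\to\C^{N'}$ whose graph over $M$ lies in $\Gamma$ agrees, up to any given order, with an algebraic holomorphic germ whose graph over $M$ lies in $\Gamma$.
\end{defi}

We recall some facts from \cite{Bi} and \cite{MW} (see also \cite{GS}). After a polynomial automorphism of $\C^2$, a germ of a real algebraic Bishop surface is given by
$$M:\ w=E(z,\ovl z),\qquad E(z,\zeta)=q_\gamma(z,\zeta)+O(3),$$
where $E$ is an algebraic power series, $q_\gamma=z\zeta+\gamma(z^2+\zeta^2)$ for $0\leq\gamma<\infty$, and $q_\infty=z^2+\zeta^2$. The surface is elliptic, parabolic or hyperbolic according as $\gamma<1/2$, $\gamma=1/2$ or $\gamma>1/2$.

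Let $\cO=\C\{z,\zeta\}$ and let $\cN\subset\cO$ be the ring of algebraic series. We set
$$f^*(z,\zeta)=\ovl f(\zeta,z),\qquad A=\C\{z,E\},\qquad B=A^*.$$
Thus $A$ and $B$ consist of the complexified restrictions to $M$ of holomorphic and antiholomorphic germs.

When $\gamma\neq0$, the rings $A$ and $B$ are the rings of invariants of two algebraic involutions $\tau_1$, $\tau_2$ of $(\C^2,0)$, the Moser-Webster involutions. They are conjugate under $(z,\zeta)\mapsto(\ovl\zeta,\ovl z)$. Their linear parts are the involutions of the quadric $w=q_\gamma(z,\ovl z)$. The linear part of $\tau_1\circ\tau_2$ has determinant $1$ and trace $\gamma^{-2}-2$, and is never the identity.

\begin{thm}\label{main}
For a germ $(M,0)$ of a real algebraic Bishop surface, the following are equivalent:
\begin{itemize}
\item[i)] $(M,0)$ has the Nash-Artin approximation Property;
\item[ii)] $\gamma\neq0$ and $\tau_1\circ\tau_2$ has finite order;
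\item[iii)] $\gamma=1/(2\cos\pi r)$ with $r\in\Q\cap(0,1/2]$, and $(M,0)$ is biholomorphic to the quadric $w=q_\gamma(z,\ovl z)$.
\end{itemize}
In this case the biholomorphism in iii) can be chosen algebraic.
\end{thm}

We will mostly use i) through the next lemma.

\begin{lem}\label{red}
Assume that $(M,0)$ has the Nash-Artin approximation Property and that $E(0,\zeta)\not\equiv0$. Consider a finite system of polynomial equations with coefficients in $\cN$, each unknown being required to lie in $A$, in $B$ or in $\cO$. Then every solution can be approximated to any order by algebraic solutions. When $\gamma\neq0$, the system may also involve the compositions of the unknowns with $\tau_1\circ\tau_2$ and its iterates.
\end{lem}

\begin{proof}
Let $n$ be the order of $E(0,\zeta)$. By Weierstrass division, $1,\zeta,\ldots,\zeta^{n-1}$ is a basis of $\cO$ over $A$, and the coordinates of an element of $\cN$ are algebraic series in $(z,w)$. We replace the unknowns in $\cO$ by their coordinates, and we write those in $B$ as conjugates of unknowns in $A$.

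We also regard the coordinates of the coefficients as unknowns, subject to their minimal polynomials over $\C[z,w]$. These polynomials have finitely many roots, so an approximation of high order leaves these coordinates unchanged. The new system says that the graph of a holomorphic map over $M$ lies in a real algebraic set. This proves the first claim.

If $\gamma\ne0$ and $f=f_0+\zeta f_1$ with $f_0,f_1\in A$, then $f\circ\tau_1=f_0+(\zeta\circ\tau_1)f_1$. A similar formula holds for $\tau_2$. So the second claim follows from the first one by adding unknowns.
\end{proof}

\section{A difference equation without algebraic solutions}\label{alg}

In this section $\s$ is an algebraic germ of a biholomorphism of $(\C^2,0)$ of infinite order, and $a$ is a nonzero component of $\s-\id$. We consider the equation
\begin{equation}\label{diff}
f+g\circ\s=a\,Q(f,\,g,\,b;\ f\circ\s,\,g\circ\s,\,b\circ\s)
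\end{equation}
in the unknowns $f$ and $g$. Here $b\in\cN$, and $Q(u;v)$ is a complex polynomial of degree at most $6$ in $u=(u_1,u_2,u_3)$ and at most $6$ in $v=(v_1,v_2,v_3)$.

\begin{prop}\label{noalg}
For a suitable $b\in\cN$, there are arbitrarily small polynomials $Q$ such that \eqref{diff} has no solution in $\cN^2$.
\end{prop}

The proof combines two known ideas. A generic hypersurface contains no large grid (compare \cite{Bu}), and the iterates of an algebraic element can be studied through the degrees of their Galois closures, as in \cite{Ba}.

\begin{proof}
No iterate of $\s$ is the identity, so we can choose linear coordinates $(x,y)$ such that the series $x_k=x\circ\s^k$, $k\in\Z$, are pairwise distinct. Let $K$ be the field generated over $\C$ by all the $x_k$ and $y\circ\s^k$. Let $\Omega$ be an algebraic closure of the fraction field of $\cN$; it is algebraic over $K$. Composition with $\s$ extends to an automorphism of $\Omega$ that maps $K$ onto itself.

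\emph{Choice of $b$.} Let $K_n\subset K$ be generated by the $x_k$ and $y\circ\s^k$ with $|k|\leq n$. It is the function field of a smooth affine surface on which these functions are regular. For all but finitely many $c\in\C$, the divisors $\{x_k=c\}$, $|k|\le n$, are nonempty and reduced, and no two have a common component. We choose $c\neq0$ for which this holds for every $n$. Then the elements $1-x_k/c$ are independent in $K^\times/K^{\times7}$. We set $b=(1-x/c)^{1/7}$. By Kummer theory,
\begin{equation}\label{kummer}
[K(b,b\circ\s,\ldots,b\circ\s^n):K]=7^{n+1}\qquad(n\geq0).
\end{equation}

\emph{Choice of $Q$.} Call grid a product of two subsets of $\Omega^3$ with $7$ elements each. Grids depend on $42$ parameters. By Lagrange interpolation, vanishing on a given grid imposes $49$ independent linear conditions on the polynomials of bidegree at most $(6,6)$. So those vanishing on some grid lie in a proper algebraic subset. The map $Q\mapsto u_1+v_2-aQ$ is an affine automorphism of the space of these polynomials over $\Omega$, and any ball of complex polynomials is Zariski dense in that space. Hence there are arbitrarily small complex $Q$ such that $u_1+v_2-aQ$ vanishes on no grid.

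Assume that $(f,g)\in\cN^2$ solves \eqref{diff}. Set $\xi_k=(f,g,b)\circ\s^k$, and let $L_k$ be the Galois closure of $K(\xi_k)$ over $K$. Our automorphism maps $L_k$ onto $L_{k+1}$. By \eqref{kummer}, the prime $7$ divides $[L_0\cdots L_{n+1}:L_0\cdots L_n]$ for some $n$. This degree divides
$$[L_nL_{n+1}:L_n]=[L_0L_1:L_0]=[L_0L_1:L_1],$$
where the last equality holds because $[L_0:K]=[L_1:K]$.

Let $G_i=\Gal(\Omega/L_i)$. The group $G_0$ acts on the conjugates of $\xi_1$ through a group of order $[L_0L_1:L_0]$, so one of its orbits has at least $7$ elements. All its orbits have the same size, since $G_0$ is normal in $\Gal(\Omega/K)$. Thus $G_0\xi_1$ has at least $7$ elements, and likewise $G_1\xi_0$.

For $s\in G_0$ and $t\in G_1$ we have $st(\xi_0,\xi_1)=(t\xi_0,s\xi_1)$. The polynomial $u_1+v_2-aQ$ has coefficients in $K$ and vanishes at $(\xi_0,\xi_1)$. So it vanishes on $G_1\xi_0\times G_0\xi_1$, which contains a grid. This is a contradiction.
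\end{proof}

\section{Convergent solutions}\label{conv}

In this section and the next one, $\s\neq\id$ is a germ of a biholomorphism of $(\C^2,0)$, and $Z$ is its set of fixed points. All functions are considered near $0$. We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

\begin{defi}\label{adapted}
A pair of real functions $(\rho,\chi)$ is adapted to $\s$ if
\begin{itemize}
\item[i)] $\rho$ is Lipschitz and $\rho(p)\asymp|p|$; outside $Z$ it is smooth, $d\rho\neq0$, and its Levi form is positive on $\ker\partial\rho$;
\item[ii)] $\chi$ is defined and smooth outside $Z$, $0\leq\chi\leq1$, and $|\nabla\chi(p)|\lesssim|\s(p)-p|^{-1}$;
\item[iii)] $\chi=0$ where $\rho\circ\s>\rho$, and $\chi=1$ where $\rho\circ\s^{-1}>\rho$.
\end{itemize}
\end{defi}

This notion does not depend on the holomorphic coordinates.

\begin{prop}\label{solve}
Let $a$ be a nonzero component of $\s-\id$ and let $b\in\cO$. If $\s$ has an adapted pair, then \eqref{diff} has a solution in $\cO^2$ for every sufficiently small $Q$.
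\end{prop}

\begin{proof}
For small $c>0$ set
$$V_c=\{\rho<c\},\quad U_c=V_c\cap\s(V_c),\quad U'_c=\s^{-1}(U_c),\quad W_c=U_c\cap U_c'.$$
By iii), $\chi=1$ near $V_c\setminus U_c$ and $\chi=0$ near $V_c\setminus U'_c$. In particular $V_c=U_c\cup U'_c$. By i), $V_c\setminus\{a=0\}$ is locally pseudoconvex in the Stein manifold obtained by removing $\{a=0\}$ from a ball. Hence it is Stein \cite{DG}.

Let $e\in L^2(W_c)$ be holomorphic. The form $ae\,\ovl\partial\chi$ extends by zero to a closed form on $V_c\setminus\{a=0\}$. By ii), its $L^2$ norm is $\lesssim\|e\|_{L^2}$. On a bounded pseudoconvex open set, $\ovl\partial$ can be solved in $L^2$ with a constant depending only on the diameter \cite{Ho}. Let $v$ be the minimal solution of $\ovl\partial v=ae\,\ovl\partial\chi$, and set
$$f=\chi ae-v\ \text{ on }U_c,\qquad g\circ\s=(1-\chi)ae+v\ \text{ on }U'_c.$$
These functions are holomorphic outside $\{a=0\}$ and square integrable, so they extend across this curve. We obtain a linear operator $T_c:e\mapsto(f,g)$, bounded in $L^2$ uniformly in $c$, such that $f$ and $g$ are holomorphic on $U_c$ and $f+g\circ\s=ae$ on $W_c$.

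We now apply Newton's method. Write the right side of \eqref{diff} as $aQ[f,g]$. It is defined on $W_c$ when $f$ and $g$ are defined on $U_c$. Fix a small $c$ and set $c_n=c(1+2^{-n})$. Suppose that $f_n$, $g_n$ are holomorphic and bounded by $1$ on $U_{c_n}$, and that
$$f_n+g_n\circ\s-aQ[f_n,g_n]=ae_n$$
with $e_n$ bounded and holomorphic on $W_{c_n}$. We start with $f_0=g_0=0$.

The differential $Q'[f_n,g_n]$ has small operator norm in $L^2$ when $Q$ is small. So a Neumann series gives a solution of $e-Q'[f_n,g_n]T_{c_n}e=-e_n$ with $\|e\|_{L^2}\leq2\|e_n\|_{L^2}$. We set $(f_{n+1},g_{n+1})=(f_n,g_n)+T_{c_n}e$. Since $\rho$ is Lipschitz, the distance from $U_{c_{n+1}}$ to the complement of $U_{c_n}$ is $\gtrsim2^{-n}$. The mean value inequality and Taylor's formula give
$$\sup_{U_{c_{n+1}}}|T_{c_n}e|\leq C4^n\|e_n\|_\infty,\qquad\|e_{n+1}\|_\infty\leq C16^n\|e_n\|^2_\infty,$$
the second bound being valid as long as $f_{n+1}$, $g_{n+1}$ are bounded by $1$.

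If $Q$ is small enough, it follows by induction that $\|e_n\|_\infty\leq32^{-n}\|e_0\|_\infty$ and that the $f_n$, $g_n$ stay bounded by $1$. They converge on $U_c$ to a solution.
\end{proof}

\section{Construction of adapted pairs}\label{constr}

\subsection{A correction along the orbits}
We fix a smooth function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We also fix a smooth function $\iota>0$ on $\R$ with $\iota(t)=1/t$ for $t\geq1$.

\begin{lem}\label{transport}
Let $\rho_0$, $\mu$ and $h_\pm\geq0$ be smooth outside $Z$, with $\rho_0\circ\s-\rho_0=h_+-h_-$. Set $k_\pm=(1-\beta(\pm\mu))h_\pm$. Assume that, for some integer $N$,
\begin{itemize}
\item[a)] $\mu(p)<-1$ implies $\mu(\s(p))<0$;
\item[b)] $k_\pm(p)\neq0$ implies $\pm\mu(\s^j(p))\geq2$ for some $0\leq j\leq N$.
\end{itemize}
Define
$$k_{\pm,j}=k_\pm\,\beta(\pm\mu\circ\s^j)\,\iota\Big(\sum_{n=0}^N\beta(\pm\mu\circ\s^n)\Big),\qquad v_\pm=\sum_{1\leq i\leq j\leq N}k_{\pm,j}\circ\s^{-i}.$$
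Then $\rho=\rho_0-v_++v_-$ and $\chi=1-\beta(\mu+1)$ satisfy condition iii) of Definition \ref{adapted}.
\end{lem}

\begin{proof}
By b) we have $\sum_{j=0}^Nk_{\pm,j}=k_\pm$, so $v_\pm\circ\s-v_\pm=k_\pm-\sum_{j=0}^Nk_{\pm,j}\circ\s^{-j}$. Therefore
$$\rho\circ\s-\rho=\beta(\mu)J_+-\beta(-\mu)J_-$$
with $J_\pm\geq0$. If $\rho(\s(p))>\rho(p)$, then $\mu(p)>1$. If $\rho(\s^{-1}(p))>\rho(p)$, then $\mu(\s^{-1}(p))<-1$, and $\mu(p)<0$ by a).
\end{proof}

It remains to choose the data so that the correction preserves pseudoconvexity. This is easy near an irrational rotation, and no Diophantine condition is needed.

\begin{prop}\label{irrational}
If $d\s(0)$ has eigenvalues $e^{\pm i\alpha}$ with $\alpha/\pi\in\R\setminus\Q$, then some iterate of $\s$ has an adapted pair.
\end{prop}

\begin{proof}
Here $Z=\{0\}$. Diagonalize $d\s(0)$, write $p=(x,y)$, and set $\mu=K\re(x/|p|+y^2/|p|^2)$. On each circle $t\mapsto(e^{it}x,e^{-it}y)$, this is a nonzero trigonometric polynomial of mean zero. By compactness, for large $K$ it takes values $>3$ and $<-3$ on every such circle. Replacing $\s$ by an iterate, we make $\alpha$ as small as we wish. Then a) and b) hold near $0$ for some $N$, whatever $h_\pm$ are.

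Take $\rho_0=|p|$, $h_-=C|p|^2$ and $h_+=\rho_0\circ\s-\rho_0+h_-$, with $C$ so large that $h_+\geq0$. Then $|\nabla^jv_\pm|\lesssim|p|^{2-j}$ for $j\le2$, while the Levi form of $\rho_0$ is at least $1/(4|p|)$ on unit vectors. Since $|\nabla\chi|\lesssim1/|p|$, the pair given by Lemma \ref{transport} is adapted.
\end{proof}

\subsection{Critical points of subharmonic functions}
When $d\s(0)$ is unipotent, $\s$ is close to the flow of a vector field. The delicate points are those where this field is complex tangent to the level sets of $\rho_0$. We treat them with a lemma in one variable.

\begin{lem}\label{plane}
Let $Q_\theta$ be a nondegenerate real quadratic form on $\C$ with $\Delta Q_\theta>0$, and let $e_\theta$ be a unit complex number, both smooth in $\theta\in\R/2\pi\Z$. Let $\eta>0$. There is a smooth family of real functions $V_\theta$, supported in a fixed disc, such that $U=Q_\theta+V_\theta$ is strictly subharmonic and satisfies, at each of its critical points,
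\begin{equation}\label{good}
|e_\theta^2U_{zz}+U_{z\ovl z}|<\eta\,U_{z\ovl z}.
\end{equation}
\end{lem}

\begin{proof}
In real terms, \eqref{good} reads $2|(\Hess U)e_\theta|<\eta\Delta U$. We fix an even cutoff function $\vartheta$, supported in $(-1,1)$ and equal to $1$ near $0$.

\emph{Step 1. We arrange that \eqref{good} fails only at nondegenerate minima.} There is nothing to do if $Q_\theta$ is definite. Otherwise $Q_\theta=\alpha g_0^2-\alpha'\xi_0^2$ with $\alpha>\alpha'>0$, in oriented orthonormal coordinates $(g_0,\xi_0)$. These are defined up to a common sign, on which the construction will not depend.

For $s\in[0,1]$, choose a smooth family of even functions $k_s$ such that
$$k_s'(\xi)=-2\xi\big((\xi^2-1)^2+1-3s\big)\quad\text{for }|\xi|\leq2,$$
$k_s'\neq0$ for $|\xi|\geq2$, and $k_s=-\xi^2$ for $|\xi|\geq3$. At any critical point with $0<|\xi|<1$ we have $k_s''>0$. Let $s=s(\theta)$ be smooth, equal to $0$ on one arc and to $1$ on another.

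We construct a diffeomorphism $\Psi_\theta$ that commutes with $z\mapsto-z$ and is supported in three disjoint discs, centered at $(0,0)$ and $(0,\pm3/2)$. In each disc it is a rotation whose angle is cut off radially. It is a rigid rotation near $0$ and near the two segments $\{g_0=0,\ 1\leq|\xi_0|\leq2\}$. Set $(g,\xi)=(g_0,\xi_0)\circ\Psi_\theta$. We require that $dg(e_\theta)=0$ at the origin when $s(\theta)<1$, and on $\{g=0,\ 1\leq|\xi|\leq2\}$ when $s(\theta)>0$. Each requirement prescribes an angle only on a proper arc of values of $\theta$, so both can be met smoothly. Consider
$$U=\alpha g^2-\alpha'\xi^2+\alpha'\vartheta(g)\big(k_s(\xi)+\xi^2\big)+w(g).$$
Outside a fixed compact set we have $U=Q_\theta+w(g_0)$. We take $w$ smooth, even, convex, affine near $\pm\infty$, and equal to $\cosh(\Lambda g)$ on the range of $g$ over this compact set.

We have $\Delta(w(g))=w''|\nabla g|^2+w'\Delta g$. So for large $\Lambda$ the function $U$ is strictly subharmonic. Moreover $\partial U/\partial g$ then has the sign of $g$. The critical points are thus given by $g=k_s'(\xi)=0$, and the Hessian there is
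$$(2\alpha+\Lambda^2)\,dg^2+\alpha'k_s''\,d\xi^2.$$
At such a point, either $k_s''>0$, or $dg(e_\theta)=0$; note here that $k_1''(0)>0$. In the first case we have a nondegenerate minimum. In the second case \eqref{good} holds for large $\Lambda$.

Finally we replace $w(g)$ by $\vartheta(|z|/R)w(g)$ with $R$ large. Since $w$ has linear growth, this keeps $U$ strictly subharmonic and creates no critical point.

\emph{Step 2. We correct the minima.} The critical points $(\theta,z)$ where \eqref{good} fails form a compact set. It is covered by finitely many branches $z(\theta)$ of nondegenerate minima, defined over arcs. For one such branch, let $r$ be so small that $U$ is uniformly strictly convex on $|z-z(\theta)|\leq r$. We add to $U$ the function
$$\phi(\theta)\,\vartheta\big(|z-z(\theta)|/r\big)\,w\big(\im(\ovl e_\theta(z-z(\theta)))\big),\qquad w(t)=\Lambda^{-1}(t^2+\Lambda^{-4})^{1/2},$$
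where $\phi\geq0$ is a cutoff function on the arc. Here $w$ is convex, $w$ and $w'$ are $O(1/\Lambda)$, and $w''(0)=\Lambda$. For large $\Lambda$ the function $U$ stays strictly convex on the disc, with the same critical point. At this point $(\Hess U)e_\theta$ is unchanged and $\Delta U$ increases by $\phi(\theta)\Lambda$. So \eqref{good} now holds where $\phi=1$, and it persists where it held before. We treat the branches one after the other.
\end{proof}

\subsection{A function attached to a vector field}
We regard a holomorphic vector field $X$ both as a map to $\C^2$ and as a derivation of type $(1,0)$. We set $Y=X+\ovl X$. For a real function $\rho_0$ with $d\rho_0\neq0$, we denote by $L$ a unit $(1,0)$-vector in $\ker\partial\rho_0$, and by $\lambda$ the value of the Levi form of $\rho_0$ on $L$.

\begin{lem}\label{weight}
Let $X\not\equiv0$ vanish to order $\kappa\geq1$ at $0$, with zero set $Z$, and let $\eta>0$. There are Lipschitz functions $d\geq0$ and $\rho_0$, and a constant $c>0$, such that
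\begin{itemize}
\item[1)] $d^{-1}(0)=Z$, $d\lesssim|p|$, $|X|\lesssim d\,|p|^{\kappa-1}$, and $|X(p')|\asymp|X(p)|$ for $|p'-p|\leq c\,d(p)$;
\item[2)] $\rho_0\asymp|p|$; outside $Z$ it is smooth, with $|\nabla\rho_0|\asymp1$, $|\nabla^j\rho_0|\lesssim d^{1-j}$ for each $j\ge1$, and $\lambda\asymp1/d$;
\item[3)] outside $Z$, if $|X\rho_0|\leq c|X|$ then $|XY\rho_0|\leq\eta\,X\ovl X\rho_0$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1. The function $d$.} Take three nonzero linear combinations $a_1,a_2,a_3$ of the components of $X$, any two of which span these components. Choose linear coordinates such that $x=0$ is not tangent to the curve $\mathcal C=\{a_1a_2a_3=0\}$. Each $a_\nu$ is a unit times a product of at least $\kappa$ factors $F=y-y_i(x)$, where $y_i$ is a Puiseux series of order $\geq1$.

Consider the quantities $(|F|^2+|\widetilde F|^2)^{1/2}$, where $F$ is a factor of $a_\nu$ and $\widetilde F$ is a factor of $a_{\nu'}$ with $\nu\ne\nu'$. Let $d$ be their minimum and $m$ their sum. The factors have bounded gradients, so $d$ and $m$ are Lipschitz. At any point $p$, two of the $a_\nu$ have a factor of modulus $\leq d$. Also, two of them have all their factors of modulus $\geq d/\sqrt2$. This gives 1).

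Outside $Z\cup\{x=0\}$, the function $m$ is smooth and plurisubharmonic. Its Levi form on a vector $v$ is at least $|dF(v)|^2/(4d)$, where $F$ belongs to a pair attaining the minimum.

\emph{Step 2. The complex tangencies.} Let $\pi$ be a composition of blow-ups, with exceptional divisor $\cE$, after which $P=[p]$ and $R=[X(p)]$ become holomorphic maps to $\PP^1$. For a Hermitian product on $\C^2$, let $T\subset\cE$ be the set where $R\perp P$. At a point of $T$ the lines $R$ and $P$ are distinct. So $\langle R,P\rangle$, computed with local lifts, is a submersive function of the Hermitian product.

By Sard's theorem we can choose the product so that $T$ avoids the singular points of $\cE$ and the strict transform of $\mathcal C$, and so that $\langle R,P\rangle$ vanishes transversally on $\cE$. Then $T$ is finite. We use this product in the rest of the proof.

Let $q\in T$. Take orthonormal coordinates $(x',y')$ whose axes are $P(q)$ and $R(q)$. Near $q$, the function $x'\circ\pi$ and the Jacobian of $\pi$ vanish only on $\cE$. So there are coordinates $(u,t)$ centered at $q$ with
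$$x'=u^k,\qquad y'=y_0(u)+u^lt,\qquad l\geq k,\quad y_0=O(u^{k+1}).$$
We have $X=\psi D$, where $\psi$ is a unit times an integer power of $u$, and
$$D=u^l\big(g\,\partial_{x'}+\partial_{y'}\big)=\alpha\,u\partial_u+\alpha'\partial_t,\qquad\alpha=\frac{gu^{l-k}}k,\quad\alpha'=1-\frac{g\,y_0'(u)}{ku^{k-1}}-l\alpha t,$$
with $g(u,t)$ holomorphic and $g(0,0)=0$. Transversality means that $g+\ovl{y'/x'}$, restricted to $u=0$, has a nondegenerate zero at $t=0$.

We claim that $d\asymp|u|^l$ near $q$. The gradients in $p$ of $t$ and $\log u$ are $O(|u|^{-l})$. So the distance to $\mathcal C$, and hence $d$, is $\gtrsim|u|^l$. The reverse inequality is clear if $l=k$. If $l>k$, then $g_t(0,0)\neq0$, so $|\partial g/\partial y'|\asymp|u|^{-l}$. But $|\nabla g|\lesssim1/d$ by 1) and Cauchy's estimates. This proves the claim.

If $l=k$, then $P$ is not constant on $\cE$ near $q$, so $q$ lies on the first exceptional curve. Since $q$ is a smooth point of $\cE$ outside the strict transform of $\mathcal C$, the line $P(q)$ is then not tangent to $\mathcal C$.

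\emph{Step 3. A function satisfying 2).} Let $\vartheta\geq0$ be a cutoff function on $\PP^1$, equal to $1$ near the tangent directions of $\mathcal C$. We take it to vanish near the direction $x=0$, and near $P(q)$ for those $q\in T$ with $l=k$. Set
$$\rho_1=|p|+\e_0\,\vartheta([p])\,m.$$
For small $\e_0>0$, all of 2) is clear for $\rho_1$ except the lower bound for $\lambda$. The terms of the Levi form that contain derivatives of $\vartheta$ are $O(\e_0/|p|)$. They are absorbed by the Levi form of $|p|$, so $\lambda\gtrsim1/|p|$. This suffices unless $d/|p|$ is small.

When $d/|p|$ is small we have $\vartheta=1$. For $F$ as in Step 1, the value of $dF$ on the radial vector $p$ is $y-xy_i'(x)=O(d)+o(|p|)$. The vector $L$ is almost orthogonal to $p$, and $|dF|\asymp1$. So $|dF(L)|\gtrsim1$, and $\lambda\gtrsim1/d$.

We have $X\rho_1=\langle X,p\rangle/(2|p|)+O(\e_0|X|)$. Fix small charts as above around the points of $T$, and then take $\e_0$ small. Outside these charts we get $|X\rho_1|\gtrsim|X|$.

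In a chart, write $u=re^{i\theta}$. If $P(q)$ lies in the support of $\vartheta$, each factor $F$ is holomorphic in $(u^{1/n},t)$ for some $n$, and vanishes only for $u=0$. So it is a power of $u^{1/n}$ times a unit. It follows, in all cases, that $\nabla\rho_1$ is a smooth function of $(r^{1/n},\theta,t)$ up to $r=0$. The same is then true of
$$\Gamma=|u|^{-l}D\rho_1.$$
For $r=0$ and $\e_0=0$, this is $g+\ovl{y'/x'}$ times a nonvanishing function. So for $r=0$ and small $\e_0$, it has a unique zero $t=\tau(\theta)$, which is nondegenerate and smooth in $\theta$. If $l=k$ then $\tau=0$. Hence, in all cases, $\alpha=0$ and $\alpha'=1$ at this zero.

Thus $|u|^{-l}D^2\rho_1$ and $|u|^{-l}\ovl DD\rho_1$ take the values $\Gamma_t$ and $\Gamma_{\ovl t}$ there. The second value is real. It is positive, because the direction of $D$ tends to that of $L$ and $\lambda\asymp|u|^{-l}$. So
$$Q_\theta(z)=\re(\Gamma_tz^2)+\Gamma_{\ovl t}|z|^2$$
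is nondegenerate and strictly subharmonic. Let $e_\theta$ be the value of $\psi/|\psi|$ at the same point, and let $V_\theta$ and $U$ be given by Lemma \ref{plane}.

\emph{Step 4. The function $\rho_0$.} We set $\rho_0=\rho_1$ outside the charts, and in each chart
$$\rho_0=\rho_1+\e^2|u|^lV_\theta(z),\qquad z=(t-\tau(\theta))/\e.$$
Let $z$ range over a fixed disc containing the supports of the $V_\theta$. Then
$$D\rho_0=\e|u|^l(U_z+o(1)),\quad D^2\rho_0=|u|^l(U_{zz}+o(1)),\quad D\ovl D\rho_0=|u|^l(U_{z\ovl z}+o(1)),$$
where $o(1)$ is uniformly small if we take first $\e$ and then $r$ small. Since $D\psi/\psi$ is bounded, we get
$$XY\rho_0=|\psi|^2|u|^l\big(e_\theta^2U_{zz}+U_{z\ovl z}+o(1)\big),\qquad X\ovl X\rho_0=|\psi|^2|u|^l\big(U_{z\ovl z}+o(1)\big).$$
If $c/\e$ is small, the inequality $|X\rho_0|\leq c|X|$ forces $z$ to lie in this disc, near a critical point of $U$. So 3) follows from \eqref{good}.

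The added term has gradient $O(\e)$ and Hessian $O(1/d)$, uniformly in $\e$. For fixed $\e$, its derivatives of order $j$ are $O(d^{1-j})$. On its support, the direction of $L$ is within $O(\e)$ of that of $D$, and $D\ovl D\rho_0\asymp|D|^2/d$. So 2) holds for small $\e$.
\end{proof}

\subsection{Unipotent germs}

\begin{prop}\label{unipotent}
If $\s\neq\id$ and $d\s(0)$ is unipotent, then $\s$ has an adapted pair.
\end{prop}

\begin{proof}
\emph{Step 1. Normalization.} We claim that there is a vector field $X_0$ with the following property, $d$ being given by Lemma \ref{weight} for $X_0$. For every $s>0$ there are holomorphic coordinates and $\e>0$ such that, near $0$,
\begin{equation}\label{flow}
\s(p)=p+X(p)+o(|X(p)|),\qquad X=\e X_0,\qquad|X|\leq s\,d.
\end{equation}
If $d\s(0)=\id$, take $X_0=\s-\id$ and $\e=1$, and use $\kappa\geq2$.

Otherwise we can write $\s=(x+y,\ y+b(x,y))$ with $b=O(2)$, by using $x\circ\s-x$ as second coordinate. We substitute $(\delta x,\delta\e y)$ for $(x,y)$, with $\e$ small. If $b(x,0)\equiv0$, we take $\delta=1$ and $X_0=(y,0)$. If $b(x,0)=b_0x^j+\cdots$ with $b_0\ne0$, we take $b_0\delta^{j-1}=\e^2$ and $X_0=(y,x^j)$. This proves the claim.

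By \eqref{flow}, the zero set of $X$ is $Z$. Let $\eta>0$ be a small absolute constant, to be specified below. We apply Lemma \ref{weight} to $X_0$ with $\eta^2/4$ in place of $\eta$. Its conclusions are not affected by the factor $\e\leq1$.

From now on, $o(1)$ denotes a quantity that is uniformly small when $s$, and then the neighborhood of $0$, are small. These two choices are made last, and no implied constant depends on them. Set $h=\rho_0\circ\s-\rho_0$. Cauchy's estimates on the balls of radius $c\,d$ and Taylor's formula give, for $j\leq2$ and bounded $n$,
\begin{equation}\label{taylor}
\nabla^j(\s^n-\id)=O(|X|d^{-j}),\qquad\nabla^j(h-Y\rho_0)=o(|X|d^{-j}).
\end{equation}

\emph{Step 2. The amplitude.} Where $|X\rho_0|\leq c|X|$, the direction of $X$ is within $O(c)$ of that of $L$. After decreasing $c$, Lemma \ref{weight} gives there
$$|Y^2\rho_0|\leq\eta^2\lambda|X|^2,\qquad|LY\rho_0|\leq\eta\lambda|X|.$$
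Elsewhere these two quantities are $O(\lambda|X|^2)$ and $O(\lambda|X|)$. Let $\Lambda\geq\eta$ be a smooth function of $|X\rho_0|/|X|$. We take it equal to $\eta$ where this ratio is $\leq c/2$, and to a large constant where it is $\geq c$. Then $\Xi=\Lambda\lambda|X|^2$ satisfies, everywhere outside $Z$,
$$|Y^2\rho_0|\leq\eta\,\Xi,\qquad|LY\rho_0|^2\leq\eta\lambda\,\Xi,\qquad\Xi\asymp|X|^2/d,\qquad|\nabla^j\Xi|\lesssim\Xi\,d^{-j}.$$
Set $H=h/\Xi$. By \eqref{taylor} we have $h\circ\s-h=Y^2\rho_0+o(\Xi)$, so
\begin{equation}\label{Hstep}
|H\circ\s-H|\leq\eta+o(1)(1+|H|).
\end{equation}
On any region where $H$ is bounded, \eqref{taylor} also gives
\begin{equation}\label{Hder}
|\nabla H|\lesssim\frac1{|X|},\qquad|\nabla^2H|\lesssim\frac1{d|X|},\qquad\Xi\,|LH|^2\leq(\eta+o(1))\lambda.
\end{equation}

\emph{Step 3. An oscillating function.} Let $\ell>0$ be small. Take a maximal family of points $p_j\notin Z$ such that the balls $B(p_j,\ell d(p_j)/4)$ are disjoint. Since $d$ is Lipschitz, the balls $B_j=B(p_j,\ell d(p_j))$ cover the complement of $Z$. By comparing volumes, each $3B_j$ meets fewer than $\nu$ of the others, where $\nu$ is an absolute constant. So we can choose $n_j\in\{1,\ldots,\nu\}$ such that $n_i\neq n_j$ whenever $i\ne j$ and $3B_i$ meets $3B_j$. Let $\chi_j$ be a rescaled cutoff function with values in $[0,1]$, equal to $1$ on $B_j$ and supported in $2B_j$.

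If $|X\rho_0|\geq c|X|/4$ at $p_j$, let $l_j$ be the linear form $\partial\rho_0(p_j)/X\rho_0(p_j)$. Otherwise let $l_j=\langle\,\cdot\,,X(p_j)\rangle/|X(p_j)|^2$. Set $t_j(p)=\re l_j(p-p_j)$. For small $\ell$ we have, on $3B_j$,
\begin{equation}\label{phase}
t_j\circ\s-t_j=1+O(\ell)+o(1),\qquad|\nabla t_j|\lesssim1/|X|,\qquad\Xi\,|Lt_j|^2\leq\eta\lambda.
\end{equation}
Indeed, in the first case $|Lt_j|=O(\ell/|X|)$. In the second case $\Lambda=\eta$ and $|Lt_j|\leq1/|X|$ on $3B_j$.

Set $\omega=1/(40\nu^2)$, let $N$ be the least integer $\geq2\pi/\omega$, and define
$$\mu_0=10\sum_j\chi_j\cos(n_j\omega t_j),\qquad\mu=H+\mu_0.$$
We have $|\mu_0|\leq10\nu$. For each $p\notin Z$ and $0\leq i\leq N$, \eqref{phase} gives
$$\mu_0(\s^i(p))=P(i\omega)+O(\ell)+o(1),\qquad P(\theta)=10\sum_{n=1}^\nu a_n\cos(n\theta+\phi_n),$$
where $0\leq a_n\leq1$ and $a_n=1$ for some $n$. Averaging $P$ against $1\pm\cos(n\theta+\phi_n)$ for this $n$, we find $\max P\geq5$ and $\min P\leq-5$. Moreover $\omega|P'|\leq1/4$. So, for small $\ell$, we have $|\mu_0\circ\s-\mu_0|\leq1/3$, and $\mu_0$ takes values $>4$ and $<-4$ on $\{p,\ldots,\s^N(p)\}$.

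Let $\varpi\geq0$ be smooth, with $\varpi(t)=0$ for $t\leq-1$ and $\varpi(t)-\varpi(-t)=t$. Set $h_\pm=\Xi\,\varpi(\pm H)$, so that $h=h_+-h_-$. We require $N\eta\leq1/4$, and we check the hypotheses of Lemma \ref{transport} using \eqref{Hstep}.

Suppose that $\mu(p)<-1$, so that $H(p)<10\nu$. If $H(p)\geq-20\nu-2$, then $|\mu(\s(p))-\mu(p)|<1$. If not, then $H(\s(p))<-10\nu$. In both cases $\mu(\s(p))<0$, which is a).

Suppose that $k_\pm(p)\neq0$. Then $-1<\pm H(p)<2+10\nu$. So $\pm H>-2$ on $\{p,\ldots,\s^N(p)\}$, and b) follows.

\emph{Step 4. The estimates.} Let $(\rho,\chi)$ be given by Lemma \ref{transport}. On the support of $\nabla\chi$ the function $H$ is bounded. So $|\nabla\chi|\lesssim1/|X|$ by \eqref{Hder} and \eqref{phase}. This is condition ii) of Definition \ref{adapted}.

Near any point, $v_\pm$ is a sum of at most $N^2$ terms $(\Xi\circ\s^{-i})\,G$. Here $G$ is a smooth function of the variables
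$$H\circ\s^n,\qquad t_j\circ\s^n,\qquad\chi_j\circ\s^n,$$
with $|n|\leq N$ and at most $\nu$ indices $j$. Its derivatives of order $\leq2$ in these variables are bounded by an absolute constant, and it vanishes unless $H$ is bounded. By \eqref{taylor} and \eqref{phase}, the functions $H\circ\s^n$ and $t_j\circ\s^n$ then satisfy the three estimates \eqref{Hder}. Hence
$$|v_\pm|\lesssim s^2d,\qquad|\nabla v_\pm|\lesssim s,\qquad|\nabla^2v_\pm|\lesssim1/d.$$
In particular $v_\pm$ extends by zero to a Lipschitz function across $Z$. Also $\rho\asymp|p|$, and $d\rho\neq0$ outside $Z$.

We compute the Levi form of $v_\pm$ on $L$ by the chain rule. All terms are $O(s/d)$, except those containing two first derivatives of the functions $H\circ\s^n$ or $t_j\circ\s^n$. By the last estimate in \eqref{Hder}, these contribute at most $C_0(\eta+o(1))\lambda$, where $C_0$ is an absolute constant. Finally, $\ker\partial\rho$ is within $O(s)$ of the line spanned by $L$. So the Levi form of $\rho$ on a unit vector of $\ker\partial\rho$ is at least
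$$(1-2C_0\eta-o(1))\lambda.$$
Since $N$ and $C_0$ are absolute, we may choose $\eta$ at the outset with $N\eta\leq1/4$ and $C_0\eta\leq1/4$. Then condition i) holds as well.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

When $\gamma\neq0$, we now set $\s=\tau_1\circ\tau_2$.

\subsection{The finite case}
A biholomorphism conjugates the Moser-Webster involutions. For the quadric in iii), $\s$ is linear and diagonalizable, with eigenvalues $e^{\pm2\pi ir}$. So iii) implies ii).

Assume ii). The linear part of $\s$ has finite order and is not the identity, so $\gamma$ is as in iii). The maps $\tau_1$, $\tau_2$ and $(z,\zeta)\mapsto(\ovl\zeta,\ovl z)$ generate a finite group $G$. The map
$$\Phi=\frac1{|G|}\sum_{g\in G}dg(0)^{-1}\circ g$$
is holomorphic, algebraic and tangent to the identity, and it linearizes $G$. Composition with $\Phi$ thus maps $\C\{z,q_\gamma\}$ onto $A$ and commutes with $*$. Writing $(z,q_\gamma)\circ\Phi=H(z,E)$, we get an algebraic biholomorphism $H$ that maps $M$ onto the quadric. This proves iii) and the last assertion of the theorem.

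To prove i), set
$$I_1=q_\gamma\circ\Phi,\qquad I_2=\prod_{g\in\langle\tau_1,\tau_2\rangle}(z+\zeta)\circ g.$$
These series lie in $A\cap\cN$ and are fixed by $*$. Their initial forms are coprime, because $q_\gamma(1,-1)\neq0$ and $q_\gamma$ is invariant under the linear involutions. So $I=(I_1,I_2)$ is a finite map. Hence $\cN$ has a finite basis over the ring of real algebraic series in $I$, and this is also a basis of $\cO$ over $\R\{I\}$. Moreover $A$ is generated over $\R\{I\}$ by finitely many $P_j\in A\cap\cN$.

Given $h$ and $\Gamma$, write $h(z,E)=\sum c_j(I)P_j$, where the $c_j$ are vectors of real convergent series. The conjugate of this sum is $\sum c_j(I)P_j^*$. We substitute both in the equations of $\Gamma$ and expand in the basis. This gives an equivalent system of polynomial equations in the $c_j$, whose coefficients are real algebraic series. By Artin's theorem \cite{Ar}, the $c_j$ can be approximated to any order by real algebraic solutions. This gives the required approximations of $h$.

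It remains to show that i) implies ii). We assume from now on that i) holds and that ii) fails, and we reach a contradiction in each case.

\subsection{The case $\gamma\geq1/2$}
The germ $\s$ has infinite order, and the eigenvalues of $d\s(0)$ are $e^{\pm i\alpha}$ with $\alpha$ real. Some iterate of $\s$ has an adapted pair, by Proposition \ref{irrational} if $\alpha/\pi$ is irrational and by Proposition \ref{unipotent} otherwise. For this iterate, Propositions \ref{noalg} and \ref{solve} give an equation \eqref{diff} that has a convergent solution and no algebraic one. This contradicts Lemma \ref{red}.

\subsection{The case $0<\gamma<1/2$}
The eigenvalues of $d\s(0)$ are $\nu$ and $1/\nu$, with $0<\nu<1$. Let $\phi$ be a reduced equation of the stable curve of $\s$, which is smooth. By Koenigs' theorem, there is $\psi\in\cO$ whose restriction to this curve is a coordinate that linearizes $\s$. Then $\phi$, $\psi$ and $f=\prod_{k\geq0}(1+\nu^k\psi)$ satisfy
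$$\phi\circ\s\equiv0,\qquad\psi\circ\s\equiv\nu\psi,\qquad(1+\psi)\,f\circ\s\equiv f\pmod\phi.$$
We regard the three quotients by $\phi$ as further unknowns. Lemma \ref{red} gives an algebraic solution with the same $1$-jet. For this solution, $(\phi,\psi)$ are algebraic coordinates, and the equations force $f=\prod(1+\nu^k\psi)$ on $\{\phi=0\}$. This entire function of $\psi$ has infinitely many zeros, so it is not algebraic. This is a contradiction.

\subsection{The case $\gamma=0$ and $E(0,\zeta)\not\equiv0$}
By Huang and Krantz \cite{HK}, a real analytic Bishop surface with $\gamma=0$ is biholomorphic to a surface contained in $\C\times\R$. So $A\cap B$ contains a series $W=z\zeta+O(3)$. By Lemma \ref{red} we may take $W$ algebraic. Then $A=\C\{z,W\}$ and $B=\C\{\zeta,W\}$.

Up to a unit, $W=(\zeta-\phi(z))(z-\psi(\zeta))$, where $\phi$ and $\psi$ are algebraic of order $\geq2$. They are nonzero, because the ideals $(z,W)$ and $(\zeta,W)$ have finite codimension. Let $n\geq4$ be the order of $\Theta=\psi\circ\phi$. We consider the following system in $f_1,f_2\in A$ and $g_1,g_2\in B$:
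\begin{align*}
g_1&\equiv f_1,&g_2&\equiv f_2&&\pmod{z-\psi(\zeta)},\\
g_1&\equiv f_1^n,&g_2&\equiv f_2-f_1&&\pmod{\zeta-\phi(z)}.
\end{align*}
Modulo $W$ we have $f_i=F_i(z)$ and $g_i=G_i(\zeta)$. The system then reads
$$G_i=F_i\circ\psi,\qquad F_1\circ\Theta=F_1^n,\qquad F_2\circ\Theta=F_2-F_1.$$
It is solved by a B\"ottcher coordinate $F_1$ of $\Theta$ and by $F_2=\sum_{k\geq0}F_1^{n^k}$. For every solution with the same $1$-jet, $F_1$ is invertible and $F_2\circ F_1^{-1}(t)=\sum t^{n^k}$. This lacunary series is transcendental, which contradicts Lemma \ref{red}.

\subsection{The case $\gamma=0$ and $E(0,\zeta)\equiv0$}
Moser \cite{Mo} proved that a real analytic Bishop surface with $\gamma=0$ is formally equivalent to $w=|z|^2+2\re\phi(z)$ for some $\phi=O(3)$, and that it is biholomorphic to $w=|z|^2$ if $\phi=0$. The codimension of the ideal $(z,E)$ is a formal invariant. Here it is infinite, so $\phi=0$. Thus there are holomorphic coordinates $(z',w')$ in which $M$ is given by $w'=|z'|^2$.

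Write $(1-t)^{-1/2}=\sum c_nt^n$ and set
$$h=\frac12\sum_{n\geq0}c_n^2w'^n+\sum_{n\geq0,\ k\geq1}c_{n+k}c_nz'^kw'^n.$$
On $M$, the map $(z',w',h)$ satisfies the polynomial equations
$$w'=|z'|^2,\qquad|1-z'|^2(h+\ovl h)^2=1.$$
By i) there is an algebraic solution with the same $1$-jet. For this solution, $(z',w')$ are algebraic coordinates and $h+\ovl h=|1-z'|^{-1}$ on $M$. We write $h$ in these coordinates and compare the coefficients of $|z'|^{2n}$. We find that
$$h(0,w')+\ovl h(0,w')=\sum c_n^2w'^n$$
is algebraic. But $c_n^2\sim1/(\pi n)$, so this series grows logarithmically as $w'\to1^-$, which is impossible for an algebraic function. This last contradiction completes the proof. \qed

\begin{thebibliography}{MMZ03}

\bibitem[Ar69]{Ar} M. Artin, Algebraic approximation of structures over complete local rings, \emph{Publ. Math. IHES}, \textbf{36}, (1969), 23-58.

\bibitem[Ba62]{Ba} A. E. Babbitt, Finitely generated pathological extensions of difference fields, \emph{Trans. Amer. Math. Soc.}, \textbf{102}, (1962), 63-81.

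\bibitem[BER00]{BER} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, Local geometric properties of real submanifolds in complex space, \emph{Bull. Amer. Math. Soc.}, \textbf{37}, (2000), 309-336.

\bibitem[BMR02]{BMR} M. S. Baouendi, N. Mir, L. P. Rothschild, Reflection ideals and mappings between generic submanifolds in complex space, \emph{J. Geom. Anal.}, \textbf{12}, (2002), 543-580.

\bibitem[Bi65]{Bi} E. Bishop, Differentiable manifolds in complex Euclidean space, \emph{Duke Math. J.}, \textbf{32}, (1965), 1-21.

\bibitem[Bu15]{Bu} B. Bukh, Random algebraic construction of extremal graphs, \emph{Bull. Lond. Math. Soc.}, \textbf{47}, (2015), 939-945.

\bibitem[DG60]{DG} F. Docquier, H. Grauert, Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten, \emph{Math. Ann.}, \textbf{140}, (1960), 94-123.

\bibitem[GS26]{GS} X. Gong, L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157.

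\bibitem[H\"o65]{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the $\ovl\partial$ operator, \emph{Acta Math.}, \textbf{113}, (1965), 89-152.

\bibitem[HK95]{HK} X. Huang, S. G. Krantz, On a problem of Moser, \emph{Duke Math. J.}, \textbf{78}, (1995), 213-228.

\bibitem[MMZ03]{MMZ} F. Meylan, N. Mir, D. Zaitsev, Approximation and convergence of formal CR-mappings, \emph{Int. Math. Res. Not.}, (2003), no. 4, 211-242.

\bibitem[Mir12]{Mi} N. Mir, Algebraic approximation in CR geometry, \emph{J. Math. Pures Appl.}, \textbf{98}, (2012), 72-88.

\bibitem[Mo85]{Mo} J. Moser, Analytic surfaces in $\C^2$ and their local hull of holomorphy, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, \textbf{10}, (1985), 397-410.

\bibitem[MW83]{MW} J. K. Moser, S. M. Webster, Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations, \emph{Acta Math.}, \textbf{150}, (1983), 255-296.

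\bibitem[Ro19]{Ro} G. Rond, Transcendental holomorphic maps between real algebraic manifolds in a complex space, arXiv:1905.06222.

\bibitem[Ro25]{Ro2} G. Rond, Real algebraic surfaces biholomorphically equivalent but not algebraically equivalent, arXiv:2503.08957.

\end{thebibliography}
\end{document}
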